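\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hk}{\hat k}
\begin{document}

\begin{center}{\large\bf Compressibility Can Weaken Anomalous Scaling of a Passive Scalar in an Anisotropic Flow}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
A passive tracer is considered in the rapid-change model with velocity exponent $2\eps$ and with arbitrary small-scale anisotropy and compressibility. From the stochastic equation we prove that the structure function of any real order $p\ge2$ scales with exponent $p-\eps\lambda_p+O(\eps^{3/2})$, where $\lambda_p$ is the principal eigenvalue of an explicit elliptic operator. We then show that compressibility does not always strengthen anomalous scaling. In the three-dimensional uniaxial model of Jur\v{c}i\v{s}inov\'a, Jur\v{c}i\v{s}in, Remecky and Scholtz, at strong anisotropy, it weakens the anomaly at every even order $N\ge4$. We also give ensembles with complex critical dimensions, for which the third-order structure function changes sign repeatedly across scales, and an ensemble with a logarithmic correction.
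\end{abstract}

\section{Introduction}

Kraichnan's model \cite{Kra} describes a scalar carried by a Gaussian velocity that is white in time and self-similar in space. The structure functions of the scalar deviate from dimensional scaling. The deviations were calculated by the zero-mode method \cite{zero} and by the renormalization group with the operator product expansion \cite{AAV}. The second method expresses them through critical dimensions of products of scalar gradients.

Small-scale anisotropy was added in Ref.~\cite{AAHN}. It mixes these products, so that the critical dimensions become eigenvalues of a matrix. The authors pointed out that complex eigenvalues would give oscillations and Jordan blocks would give logarithms, but neither appeared in the cases they studied. For isotropic flows, on the other hand, compressibility was found to strengthen the anomaly \cite{comp}.

Jur\v{c}i\v{s}inov\'a, Jur\v{c}i\v{s}in, Remecky and Scholtz \cite{JJRS} combined the two effects. They evaluated the one-loop eigenvalues for orders up to eleven and concluded that compressibility lowers the critical dimensions in the anisotropic case as well. They too found no oscillations or logarithms. The conclusion about compressibility was repeated for a related ensemble in Ref.~\cite{JJRS2}.

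All these higher-order calculations are formal. In the isotropic model, second-order regularity is rigorously understood throughout the weakly compressible range \cite{DGP}. The higher-order thresholds of Ref.~\cite{BP} concern the initial value problem and not the steady state. The closest rigorous result known to us is due to Armstrong and Zahedi \cite{AZ}. They treat a time-independent, isotropic, incompressible flow with small Hurst exponent $H$, and obtain the first-order exponents with relative error $O(1/|\ln H|)$, for orders up to nearly $H^{-1/2}$. We know of no corresponding theorem for anisotropic or compressible flows.

The present paper has three results.
\begin{enumerate}
\item For any anisotropy and compressibility, the one-loop exponent governs the true structure function of each real order $p\ge2$, with relative error $O(\eps^{1/2})$ in the anomaly (Theorem~\ref{t1}).
\item The conclusion of Ref.~\cite{JJRS} holds at weak anisotropy, but fails at strong anisotropy within the model of that paper, already at fourth order (Theorem~\ref{t3}).
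\item Oscillations and logarithms both occur when the divergence is correlated with the vorticity along an axis (Theorems~\ref{t2} and~\ref{t4}).
\end{enumerate}
The picture of a coarse-grained gradient multiplied by a random matrix at each scale is taken from Refs.~\cite{MOW,AZ}. In place of the homogenization used there, we use an exact flow equation for a filtered field, in the spirit of Polchinski's equation \cite{Pol}.

Section~\ref{s2} defines the model. The flow equation is derived in Sec.~\ref{s3}, and the scaling laws are deduced from it in Sec.~\ref{s4}. Section~\ref{s5} analyzes the exponents, and Sec.~\ref{s6} concludes. Steady states are constructed in the Appendix.

\section{The model of a passive tracer}\label{s2}

Let $d\ge2$, $0<\eps\le1/4$ and $0<\nu\le1$. The tracer $\theta=G\cdot x+\vartheta$ obeys
\begin{equation}
\partial_t\theta+v\cdot\nabla\theta=\nu\Delta\theta-\gamma\vartheta+f ,
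\end{equation}
where $G$ is a mean gradient and $\gamma\ge0$ is a damping rate. The force $f=\dot B$ is Gaussian with covariance $\delta(t-t')C_f(x-x')$, and $C_f$ is a Schwartz function. At least one of $G$ and $C_f$ is nonzero.

The velocity $v=\dot W$ is Gaussian and independent of $f$. Its covariance is $\delta(t-t')D(x-x')$, with
\begin{equation}
D(x)=\int{\cal E}(k)R(\hk)e^{ik\cdot x}dk,\qquad
{\cal E}(k)=\frac{4\eps}{|S^{d-1}|}(1+k^2)^{-d/2-\eps}.
\end{equation}
The integral scale and the amplitude have been fixed by the choice of units. Here $R$ is any bounded, measurable, even function of $\hk=k/|k|$ whose values are real symmetric nonnegative matrices. We write $\langle\cdot\rangle$ for the average over $\hk$, and require that $K=\langle R\rangle$ be positive definite.

The model of Ref.~\cite{JJRS} has $G=0$, $\gamma=0$ and
\begin{equation}\label{fam}
R=\bigl(1+\alpha_1(n\cdot\hk)^2\bigr)P+\alpha_2\,Pn\otimes Pn+\alpha Q,\qquad Q=\hk\otimes\hk,\quad P=I-Q.
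\end{equation}
The unit vector $n$ is the axis, $\alpha_{1,2}>-1$ measure the anisotropy, and $\alpha\ge0$ measures the compressibility.

The equation is understood in its It\^o form, tested against Schwartz functions:
\begin{equation}\label{ito}
d\theta=\bigl[(\nu I+\tfrac12D(0)):\nabla^2\theta-\gamma\vartheta\bigr]dt-dW\cdot\nabla\theta+dB .
\end{equation}
A \emph{steady state} is an adapted solution such that $\vartheta$ has a law invariant under space-time translations, has all moments, and is continuous in $(t,x)$ in every $L^p$ of the probability space. Steady states exist if $\gamma>0$, and also if $\gamma=0$, $G=0$, $d\ge3$ (see the Appendix). Our results hold for every steady state.

Fix a real $p\ge2$ and write $\|X\|=(\E|X|^p)^{1/p}$. We study the direction-averaged structure function
\[
S_p(r)=\bigl\langle\,\E|\theta(r\hk)-\theta(0)|^p\,\bigr\rangle .
\]
Constants $C$ may depend on $p,d,R,\gamma,G,C_f$. They never depend on $\eps$, $\nu$, the scale or the steady state. The sign $\asymp$ means two-sided bounds with such constants.

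\section{Coarse graining and the exact flow equation}\label{s3}

Throughout, $0<\ell\le1$. Put $\sigma(\ell)=\sup_{|x|\le\ell}\|\theta(x)-\theta(0)\|$. Homogeneity and the triangle inequality give
\begin{equation}\label{sub}
\|\theta(x)-\theta(0)\|\le(1+|x|/\ell)\sigma(\ell),\qquad
\sigma(r)/r\le2\sigma(\ell)/\ell\quad(r\ge\ell).
\end{equation}

The modes with $|k|>1/\ell$ contribute the eddy diffusivity $\eta(\ell)K$, where $\eta(\ell)=\frac12\int_{|k|>1/\ell}{\cal E}\,dk$. Direct integration shows that $(1+\ell^2)^{-d/2-\eps}\le\eta(\ell)\ell^{-2\eps}\le1$. Define
\[
\kappa_\ell=\nu I+\eta(\ell)K,\qquad \nu_\ell=\nu+\eta(\ell),\qquad
\Sigma_\ell=\int_0^\ell\frac{2r\kappa_r}{\nu_r}dr,\qquad
g_\ell=\frac{\eps\ell^{2\eps}}{\nu+\ell^{2\eps}}\le\eps .
\]
Then $\Sigma_\ell\asymp\ell^2I$ and $\Sigma_\ell=\ell^2(K+O(\nu\ell^{-2\eps}))$.

Let $\phi_\ell$ be the Gaussian with Fourier transform $e^{-k\cdot\Sigma_\ell k}$, and let $\theta_\ell=\phi_\ell*\theta$. By the choice of $\Sigma_\ell$ and by (\ref{sub}),
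\begin{equation}\label{heat}
\partial_\ell\theta_\ell=\frac{2\ell}{\nu_\ell}\kappa_\ell:\nabla^2\theta_\ell,\qquad
\|\nabla^j\theta_\ell\|\le C\sigma(\ell)\ell^{-j}\quad(1\le j\le4).
\end{equation}

For $j=1$ or $2$ let $z=\nabla^j\theta_\ell(0)=\int\psi\theta\,dx$, where $\psi(x)=(\nabla^j\phi_\ell)(-x)$. For real functions $u,u'$ define
\begin{align*}
Z_a[u](k)&=-\int\partial_a\bigl(\psi(x)e^{ik\cdot x}\bigr)u(x)\,dx,\\
\Gamma[u,u']&=\int{\cal E}R_{ab}\Bigl\{{\rm Re}\,Z_a[u](k)\otimes\overline{Z_b[u'](k)}
-{\bf1}_{|k|<1/\ell}\,Z_a[u](0)\otimes Z_b[u'](0)\Bigr\}dk .
\end{align*}
Adding constants to $u$ and $u'$ does not change $\Gamma$. The subtracted term will remove the sweeping by large eddies.

\begin{lemma}\label{l1}
Let $[u]_\ell^2=\int u(\ell y)^2(1+|y|)^{-d-5}dy$. Then
\[
\frac{\ell^2}{\nu_\ell}\,|\Gamma[u,u']|\le Cg_\ell\,\ell^{-2j}[u]_\ell[u']_\ell .
\]
\end{lemma}

\begin{proof}
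Put $k=q/\ell$ and $\psi(x)=\ell^{-d-j}\tilde\psi(x/\ell)$. The function $\tilde\psi$ and its gradient have uniform Gaussian bounds. We have ${\cal E}\,dk\le C\eps\ell^{2\eps}|q|^{-d-2\eps}dq$ and
\[
Z_a[u]=-\ell^{-j-1}\int(\partial_a\tilde\psi+iq_a\tilde\psi)(y)\,e^{iq\cdot y}u(\ell y)\,dy .
\]
For $|q|\ge1$ we have $|q|^{-d-2\eps}(1+q^2)\le2$, because $d\ge2$. By Plancherel's theorem this region contributes at most $C\eps\ell^{2\eps-2j-2}[u]_\ell[u']_\ell$ to $\Gamma$.

For $|q|<1$, the function $Z[u]$ and its first two $q$-derivatives are bounded by $C\ell^{-j-1}[u]_\ell$. The expression in braces is even in $q$ and vanishes at $q=0$. It is therefore at most $Cq^2\ell^{-2j-2}[u]_\ell[u']_\ell$, and integration gives the same bound. Finally, $\nu_\ell\asymp\nu+\ell^{2\eps}$.
\end{proof}

By (\ref{sub}) and Minkowski's inequality, $\|[\theta-\theta(0)]_\ell\|\le C\sigma(\ell)$. Write $\Gamma=\Gamma[\theta,\theta]$ and $\Gamma_f=\iint\psi(x)\otimes\psi(y)\,C_f(x-y)\,dx\,dy$. Let $z_G=G$ for $j=1$ and $z_G=0$ for $j=2$.

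\begin{lemma}\label{l2}
If $\Phi\in C^2$ has polynomially bounded second derivatives, then
\begin{equation}\label{flow}
-\ell\frac{d}{d\ell}\E\Phi(z)=\frac{\ell^2}{\nu_\ell}\,
\E\bigl[\Phi''(z):(\Gamma+\Gamma_f)-2\gamma\Phi'(z)\cdot(z-z_G)\bigr].
\end{equation}
If $\Phi$ is convex, the left side is nonnegative.
\end{lemma}

\begin{proof}
By (\ref{ito}), $z$ is an It\^o process. The rate of its quadratic variation is $\Gamma_f$ plus $\Gamma$ without the subtracted term. At fixed $\ell$ and $\eps$ this rate has all moments, by the estimates just given. It\^o's formula and stationarity show that the drift of $\Phi(z)$ has mean zero.

Now regard $z$ as a field $z(x)=\nabla^j\theta_\ell(x)$, so that $\partial_az(0)=Z_a[\theta](0)$. The mean $\E\Phi(z(x))$ does not depend on $x$. Hence, for any constant symmetric matrix $A$,
\begin{equation}\label{ibp}
\E[\Phi'\cdot(A:\nabla^2)z]=-\E[\Phi'':A_{ab}\,\partial_az\otimes\partial_bz].
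\end{equation}
Split $\nu I+\frac12D(0)=\kappa_\ell+A$, with $A=\frac12\int_{|k|<1/\ell}{\cal E}R\,dk$. Equation (\ref{ibp}) turns the contribution of $A$ into the subtracted term of $\Gamma$. Thus
\[
0=\E[\Phi'\cdot(\kappa_\ell:\nabla^2)z]-\gamma\E[\Phi'\cdot(z-z_G)]+\tfrac12\E[\Phi'':(\Gamma+\Gamma_f)].
\]
By (\ref{heat}), the first term equals $(\nu_\ell/2\ell)\,d\E\Phi/d\ell$. This proves (\ref{flow}). The sign statement is (\ref{ibp}) with $A=\kappa_\ell$.
\end{proof}

We also need a bound on the forcing term. Moving the derivatives onto $C_f$ gives $|\Gamma_f|\le C$. Moreover $\sigma(1)\ge1/C$. If $G\ne0$, this holds because $\E[\theta(x)-\theta(0)]=G\cdot x$. If $G=0$, use (\ref{flow}) with $\ell=1$, $j=1$ and $\Phi=|z|^2$. All terms except the forcing term are $O(\sigma(1)^2)$. On the other hand, ${\rm tr}\,\Gamma_f$ is the integral of $k^2e^{-2k\cdot\Sigma_1k}$ against the spectrum of $f$, which is at least $1/C$. Together with (\ref{sub}), these bounds give
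\begin{equation}\label{force}
\frac{\ell^2}{\nu_\ell}|\Gamma_f|\le C\ell\,\bigl(\sigma(\ell)/\ell\bigr)^2 .
\end{equation}

\section{The scaling regime}\label{s4}

Let $w_\ell=\nabla\theta_\ell(0)$ and $\delta_\ell=(g_\ell+\ell)^{1/2}$. Note that $\delta_\ell$ increases with $\ell$. We first show that the scalar is nearly linear at each small scale.

\begin{lemma}\label{l3}
There are $\eps_0,r_0>0$ such that, for $\eps\le\eps_0$ and $\ell\le r_0$,
\begin{equation}\label{lin}
\|\theta(x)-\theta(0)-w_\ell\cdot x\|\le C\delta_\ell\,\ell\|w_\ell\|\,(1+|x|/\ell)^2,\qquad
\sigma(\ell)\asymp\ell\|w_\ell\|\asymp S_p(\ell)^{1/p}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Second derivatives.} Use (\ref{flow}) with $j=2$ and $\Phi=|z|^p$, and put $m=\E|z|^p$. The damping term is nonpositive. Lemma~\ref{l1}, (\ref{force}) and H\"older's inequality give
\[
-\ell m'\le C\delta_\ell^2\,m^{1-2/p}\sigma(\ell)^2\ell^{-4}.
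\]
Integrate the resulting bound on the derivative of $m^{2/p}$ from $\ell$ to $1$. (If $m$ vanishes somewhere, first add a positive constant to it, and then let the constant tend to zero.) For $r\ge\ell$ we have $\delta_r^2\le\delta_\ell^2\,r/\ell$. By (\ref{sub}),
\[
\|\nabla^2\theta_\ell\|^2\le C\sigma(1)^2+C\delta_\ell^2\frac{\sigma(\ell)^2}{\ell^3}\int_\ell^1\frac{dr}{r^2}
\le C\delta_\ell^2\frac{\sigma(\ell)^2}{\ell^4}.
\]
Since $\theta_s\to\theta$ in $L^p$ as $s\to0$, Eq.~(\ref{heat}) now gives
\begin{equation}\label{rem}
\|\theta-\theta_\ell\|\le C\int_0^\ell\delta_s\sigma(s)\frac{ds}s .
\end{equation}

\emph{Smaller scales.} For $0<\rho<1$, Eqs.~(\ref{heat}) and (\ref{rem}) imply
\begin{equation}\label{two}
\sigma(\rho\ell')\le C_1\rho\,\sigma(\ell')+C_1\int_0^{\ell'}\delta_s\sigma(s)\frac{ds}s .
\end{equation}
Fix $\rho$ so that $C_1\rho^{1/2}\le1/6$. Then fix $\eps_0$ and $r_0$ so that $2C_1\delta_\ell\rho^{-1/2}\le1/6$ for $\ell\le r_0$. Since $\delta_s^2\le s^{2\eps}/\nu+s$, for each given $\eps$ and $\nu$ we have $C_1\int_0^{r_1}\delta_s\,ds/s\le1/6$ once $r_1<\rho\ell$ is small enough.

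Let $M=\sup_{r_1\le r\le\ell}\sigma(r)r^{-1/2}$, which is finite. For $r_1\le r\le\rho\ell$, apply (\ref{two}) with $\ell'=r/\rho$. Use $\sigma(s)\le Ms^{1/2}$ for $s\ge r_1$, and $\sigma(s)\le Mr_1^{1/2}$ for $s<r_1$. The result is $\sigma(r)\le\frac12Mr^{1/2}$. The supremum $M$ therefore comes from $r\ge\rho\ell$, and $M\le\sigma(\ell)(\rho\ell)^{-1/2}$. Letting $r_1\to0$, we obtain
\[
\sigma(r)\le C(r/\ell)^{1/2}\sigma(\ell)\qquad(r\le\ell).
\]

\emph{Conclusion.} Equation (\ref{rem}) now gives $\|\theta-\theta_\ell\|\le C\delta_\ell\sigma(\ell)$. With Taylor's formula for $\theta_\ell$,
\[
\|\theta(x)-\theta(0)-w_\ell\cdot x\|\le C\delta_\ell\sigma(\ell)(1+|x|/\ell)^2 .
\]
Take $|x|\le\ell$ and decrease $\eps_0$ and $r_0$ if necessary. Then $\sigma(\ell)\le2\ell\|w_\ell\|$, and the reverse bound is in (\ref{heat}). The statement on $S_p$ follows because $\langle|w\cdot\hk|^p\rangle$ is a constant multiple of $|w|^p$.
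\end{proof}

Introduce the operator
\begin{equation}\label{L}
L\Phi(w)=\Bigl\langle\frac{w\cdot R(\hk)w}{\hk\cdot K\hk}\,(\hk\cdot\nabla_w)^2\Bigr\rangle\Phi(w).
\end{equation}
On polynomials in the gradient, this is the operation expressed by the one-loop diagram of Refs.~\cite{AAHN,JJRS}. We do not use the matrix elements listed there. The operator preserves the degree of homogeneity, and it does not change when $R$ is multiplied by a positive number.

For $w\ne0$ we have $\langle w\cdot Rw\rangle>0$. So $w\cdot Rw>0$ on a set of positive measure, and such a set cannot lie in a hyperplane. Hence $L$ is elliptic away from $w=0$. On functions homogeneous of degree $p$ it reduces to an elliptic operator with smooth coefficients on the sphere.

By the Krein--Rutman theorem, $L$ has exactly one eigenvalue $\lambda_p$ with a smooth positive eigenfunction $\Phi_p$ of this degree. In particular $\Phi_2=w\cdot Kw$ and $\lambda_2=2$. For every $p\ge2$ the function $\Phi_p$ is $C^2$ on all of ${\mathbb R}^d$.

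\begin{lemma}\label{l4}
Let $\Phi\in C^2({\mathbb R}^d)$ be homogeneous of degree $p$, with $|\Phi''|\le1$ on the unit sphere. For $\eps\le\eps_0$ and $\nu^{1/(2\eps)}\le\ell\le r_0$,
\begin{equation}\label{closed}
\Bigl|\ell\frac d{d\ell}\E\Phi(w_\ell)+\eps\,\E L\Phi(w_\ell)\Bigr|
\le C\bigl(\eps^{3/2}+\ell^{1/2}+\eps\nu\ell^{-2\eps}\bigr)\|w_\ell\|^p .
\end{equation}
\end{lemma}

\begin{proof}
Use (\ref{flow}) with $j=1$, and write $w=w_\ell$. The forcing and damping terms are $O(\ell)\|w\|^p$, by (\ref{force}), (\ref{lin}) and $G=\E w$.

Write $\theta-\theta(0)=w\cdot x+u$. By (\ref{lin}), $\|[u]_\ell\|\le C\delta_\ell\ell\|w\|$. By Lemma~\ref{l1} and H\"older's inequality, the terms of $\Gamma$ that contain $u$ contribute $O(\eps\delta_\ell)\|w\|^p$.

For the linear part, $Z_a[w\cdot x](k)=iw_a\,k\,e^{-k\cdot\Sigma_\ell k}$. Therefore
\[
\frac{\ell^2}{\nu_\ell}\Gamma[w\cdot x,w\cdot x]=\frac{4\eps\ell^{2\eps}}{\nu_\ell}
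\Bigl\langle(w\cdot Rw)\,\hk\otimes\hk\int_0^\infty
\frac{q^{d+1}\,e^{-2q^2\hk\cdot\Sigma_\ell\hk/\ell^2}}{(\ell^2+q^2)^{d/2+\eps}}\,dq\Bigr\rangle .
\]
We have $\ell^{2\eps}/\nu_\ell=1+O(\ell^2+\nu\ell^{-2\eps})$ and $0\le1-(1+\ell^2/q^2)^{-d/2-\eps}\le C\ell/q$. The $q$-integral is thus $(4\hk\cdot K\hk)^{-1}+O(\eps+\ell+\nu\ell^{-2\eps})$. Contracting the leading term with $\Phi''(w)$ gives $\eps L\Phi(w)$.
\end{proof}

\begin{theorem}\label{t1}
For $\eps\le\eps_0$ and $\nu^{1/(2\eps)}\le r\le r'\le r_0$,
\begin{equation}
\Bigl|\ln\frac{S_p(r')}{S_p(r)}-(p-\eps\lambda_p)\ln\frac{r'}r\Bigr|\le C+C\eps^{3/2}\ln\frac{r'}r .
\end{equation}
\end{theorem}

\begin{proof}
Take $\Phi=\Phi_p$ in (\ref{closed}). Divide by $\E\Phi_p(w_\ell)\asymp\|w_\ell\|^p$ and integrate with respect to $d\ell/\ell$ from $r$ to $r'$. The integrals of $\ell^{1/2}$ and of $\eps\nu\ell^{-2\eps}$ are bounded. By Lemma~\ref{l3}, $S_p(\ell)\asymp\ell^p\,\E\Phi_p(w_\ell)$.
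\end{proof}

Let $\zeta_p^+$ and $\zeta_p^-$ be the upper and lower limits of $\ln[S_p(r)/S_p(r_0)]/\ln r$, taken first as $\nu\to0$ and then as $r\to0$. Theorem~\ref{t1} gives
\begin{equation}\label{zeta}
\zeta_p^\pm=p-\eps\lambda_p+O(\eps^{3/2}).
\end{equation}
The dimensional value is $p(1-\eps)$, so the anomaly is $\eps(\lambda_p-p)$. For even $N$, the critical dimension $\Delta[N,0]$ of Ref.~\cite{JJRS} corresponds to $-\eps(\lambda_N-N)$.

The other eigenvalues of $L$ appear in the signed, direction-dependent functions $S_N(x)=\E[\theta(x)-\theta(0)]^N$.

\begin{theorem}\label{t2}
Let $f=0$, $G\ne0$ and $\gamma>0$. Fix an integer $N\ge2$, a unit vector $e$ and $s>0$, and put $r=\exp(-s/\eps)$. As $\eps\to0$ and $\nu\to0$,
\begin{equation}\label{win}
r^{-N}S_N(re)\longrightarrow\bigl(e^{sL}\Phi\bigr)(G),\qquad\Phi(w)=(e\cdot w)^N .
\end{equation}
Here $L$ acts on the finite-dimensional space of homogeneous polynomials of degree $N$.
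\end{theorem}

\begin{proof}
Take $p=N$. Apply (\ref{flow}) with $j=1$ to the convex function $|z-G|^p$. The left side is nonnegative, so Lemmas~\ref{l1} and~\ref{l3} give
\[
\gamma\|w_\ell-G\|^2\le C\eps\ell^{-2}\|w_\ell\|^2 .
\]
At $\ell_1=\eps^{1/4}$ it follows that $w_{\ell_1}\to G$ in $L^p$. By Theorem~\ref{t1} and Lemma~\ref{l3}, $\|w_\ell\|$ then stays bounded on $[r,\ell_1]$.

Let $\Psi_\ell=\exp(\eps\ln(\ell/r)L)\Phi$. These polynomials are bounded uniformly for $\ell\in[r,\ell_1]$. In $\ell\frac d{d\ell}\E\Psi_\ell(w_\ell)$, the explicit derivative of $\Psi_\ell$ cancels the term with $L$ in (\ref{closed}). Hence
\[
|\E\Phi(w_r)-\E\Psi_{\ell_1}(w_{\ell_1})|\le C(s)\bigl(\eps^{1/2}+\ell_1^{1/2}+\nu\bigr)\to0 .
\]
Finally, $\eps\ln(\ell_1/r)\to s$, and $r^{-N}S_N(re)-\E\Phi(w_r)\to0$ by (\ref{lin}).
\end{proof}

\section{Critical dimensions and anomalous scaling}\label{s5}

\subsection{General bounds and weak anisotropy}

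We use the standard comparison principle for principal eigenvalues. Let $\Phi\in C^2$ be homogeneous of degree $p$.
\begin{itemize}
\item If $\Phi\ge0$, $\Phi\not\equiv0$ and $L\Phi\ge\mu\Phi$, then $\lambda_p\ge\mu$.
\item If $\Phi>0$ on the sphere and $L\Phi\le\mu\Phi$, then $\lambda_p\le\mu$.
\end{itemize}
To see this, let $c$ be the maximum (respectively, the minimum) of $\Phi/\Phi_p$, and evaluate $L(\Phi-c\Phi_p)$ where it is attained. Using $\Phi_p$ as a test function for a nearby ensemble also shows that $\lambda_p$ is continuous in $R$.

The choice $\Phi=(w\cdot Kw)^{p/2}$ gives
\begin{equation}\label{q}
p(p-2)\min q\le\lambda_p-p\le p(p-2)\max q,\qquad
q(w)=\Bigl\langle\frac{(w\cdot Rw)(\hk\cdot Kw)^2}{(\hk\cdot K\hk)(w\cdot Kw)^2}\Bigr\rangle .
\end{equation}
Ellipticity gives $q>0$, and the Cauchy--Schwarz inequality gives $q\le1$. So for every ensemble and every $p>2$, the scaling is anomalous when $\eps$ is small.

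For the family (\ref{fam}) with $\alpha_1=\alpha_2=0$, the function $q$ is the constant
\[
q=\frac{d-1+3\alpha}{(d+2)(d-1+\alpha)},
\]
which reproduces the known isotropic exponents \cite{comp}. This constant increases with $\alpha$. Given $\alpha<\alpha'$, the bounds (\ref{q}) therefore imply $\lambda_p(\alpha)<\lambda_p(\alpha')$ for all $p>2$ at once, provided $|\alpha_{1,2}|$ are small enough. At weak anisotropy the conclusion of Ref.~\cite{JJRS} is correct in this sense.

\subsection{Strong anisotropy: compressibility weakens the anomaly}

\begin{theorem}\label{t3}
Consider the ensemble (\ref{fam}) with $d=3$ and $\alpha_1=0$. There is a number $A$ such that, for $\alpha_2\ge A$ and $\alpha=2\alpha_2/25$,
\[
\lambda_p(\alpha)<\lambda_p(0)\qquad\text{for $p=4$ and for all real $p\ge6$.}
\]
For each such $p$ and all sufficiently small $\eps$, one has $\zeta_p^-(\alpha)>\zeta_p^+(0)$.
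\end{theorem}

\begin{proof}
The second statement follows from the first by (\ref{zeta}).

\emph{The operator.} Take $n=e_3$, and put $X=K_{33}^{1/2}w_3$, $Y=K_{11}^{1/2}(w_1,w_2)$ and $U=|Y|^2$. Rotations about $n$ and reflections leave six coefficients in $L$. The identity $L(X^2+U)=2(X^2+U)$ fixes two of them:
\begin{align}
L={}&(aX^2+bU)\partial_X^2+\tfrac12(1-a)X^2\Delta_Y+4cX\partial_X\,Y\!\cdot\!\nabla_Y\nonumber\\
&+hU\Delta_Y+(1-b-2h)Y_iY_j\partial_i\partial_j .\label{ax}
\end{align}

Divide $R$ by $\alpha_2$ and let $\alpha_2\to\infty$ at fixed $\beta=\alpha/\alpha_2$. The limit is $R=Pn\otimes Pn+\beta Q$. With $t=\hk_3$ and $i,j\in\{1,2\}$, its components are
\[
R_{33}=(1-t^2)^2+\beta t^2,\qquad R_{i3}=t(\beta-1+t^2)\hk_i,\qquad R_{ij}=(t^2+\beta)\hk_i\hk_j .
\]
Hence $K_{11}=\frac1{15}+\frac\beta3$ and $\hk\cdot K\hk=K_{11}(1+\chi t^2)$, where $\chi=7/(1+5\beta)$. Let $I_j=\int_0^1t^{2j}(1+\chi t^2)^{-1}dt$, so that
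\[
I_0=\frac{\arctan\sqrt\chi}{\sqrt\chi},\qquad I_{j+1}=\frac1\chi\Bigl(\frac1{2j+1}-I_j\Bigr).
\]
Averaging (\ref{L}) over the azimuth gives $h=(1-b)/4$ and
\begin{gather*}
a=\frac{I_1-(2-\beta)I_2+I_3}{K_{11}},\qquad
b=\frac{(1+\chi)[\beta I_1+(1-\beta)I_2-I_3]}{2K_{11}},\\
c=-\frac{(1-\beta)I_1-(2-\beta)I_2+I_3}{2K_{11}} .
\end{gather*}
The series for the arctangent gives the following values, correct to within $10^{-5}$. This accuracy suffices for all inequalities below.
\[
\begin{array}{c|ccccc}
\beta&\chi&I_0&a&b&c\\\hline
0&7&0.457121&0.41739&0.79131&-0.20869\\
2/25&5&0.514413&0.39602&0.66477&-0.15639
\end{array}
\]

\emph{The order $p=4$.} Seek an eigenfunction $x_0X^4+X^2U+x_2U^2$. The coefficients of $X^4$ and $U^2$ in the eigenvalue equation give
\[
x_0=\frac{2(1-a)}{\lambda-12a},\qquad x_2=\frac{2b}{\lambda-10(1-b)} .
\]
The coefficient of $X^2U$ gives $H(\lambda)=0$, where
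\[
H(\lambda)=\lambda-2a-16c-2(1-b)-8b(1-a)\Bigl[\frac3{\lambda-12a}+\frac2{\lambda-10(1-b)}\Bigr].
\]
To the right of both poles, $H$ increases from $-\infty$ to $+\infty$. At its root there, $x_0$ and $x_2$ are positive, so this root is $\lambda_4$.

For $\beta=0$ one finds $H(6.58)<-0.01$. For $\beta=2/25$ one finds $H(6.51)>0.03$. Thus
\begin{equation}\label{four}
\lambda_4\big|_{\beta=2/25}<6.51<6.58<\lambda_4\big|_{\beta=0}.
\end{equation}

\emph{Lower bound for $p\ge6$ and $\beta=0$.} From (\ref{ax}),
\begin{align*}
L|X|^p&=d_0|X|^p+bp(p-1)|X|^{p-2}U,\\
L\bigl(|X|^{p-2}U\bigr)&\ge2(1-a)|X|^p+d_1|X|^{p-2}U ,
\end{align*}
where $d_0=ap(p-1)$ and $d_1=a(p-2)(p-3)+8c(p-2)+2(1-b)$. In the second line we dropped the nonnegative term $b(p-2)(p-3)|X|^{p-4}U^2$.

The positive eigenvector of this $2\times2$ matrix supplies a test function. It gives $\lambda_p\ge d_0+y$, where $y>0$ solves
\[
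y\,(y+d_0-d_1)=2b(1-a)\,p(p-1).
\]
From the table, $0<d_0-d_1\le3.34p-6.26$ and $2b(1-a)>0.922$. At $y=(p+1)/4$ the left side is at most $(p+1)(3.59p-6.01)/4$. This is less than $0.922p(p-1)$, because the difference $0.0245p^2-0.317p+1.5025$ has negative discriminant. Therefore
\begin{equation}\label{low}
\lambda_p\big|_{\beta=0}\ge0.4173\,p(p-1)+(p+1)/4 .
\end{equation}

\emph{Upper bound for $p\ge6$ and $\beta=2/25$.} Take $\Phi=(X^2+\tau U)^{p/2}$ and put $x=X^2/(X^2+\tau U)\in[0,1]$. Then
\begin{align*}
\frac{L\Phi}{p\,\Phi}={}&\bigl(a+\tau(1-a)\bigr)x+(1-b+b/\tau)(1-x)\\
&+(p-2)\bigl[ax^2+m_\tau x(1-x)+(1-b-h)(1-x)^2\bigr],
\end{align*}
where $m_\tau=b/\tau+\tau(1-a)/2+4c$.

Choose $\tau=0.65$. Then $m_\tau<0.60$ and $a+1-b-h>0.64$, so the right side is convex in $x$. At $x=1$ it is at most $0.3961(p-2)+0.789$. At $x=0$ it is at most $0.2515(p-2)+1.358$, which is the smaller of these two bounds for $p\ge6$. Therefore
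\begin{equation}\label{up}
\lambda_p\big|_{\beta=2/25}\le p\,[0.3961(p-2)+0.789].
\end{equation}
The bound (\ref{low}) exceeds (\ref{up}) by $0.0212p^2-0.1641p+0.25$. For $p\ge6$ this is more than $0.0007p^2$.

\emph{Finite $\alpha_2$.} The form (\ref{ax}) remains valid, and $a,b,c,h$ differ from their limits by $O(1/\alpha_2)$. Both $d_0+y$ and $\max_xL\Phi/\Phi$ then change by $O(p^2/\alpha_2)$, uniformly in $p\ge6$. So the gap survives for all these $p$ once $\alpha_2$ is large. Inequality (\ref{four}) survives by continuity.
\end{proof}

The compressibility in this example is moderate. The fraction $\langle\hk\cdot R\hk\rangle/\langle{\rm tr}\,R\rangle$ tends to $3/28$ as $\alpha_2\to\infty$.

In high dimension the reversal is almost complete. For the incompressible tensor $R=Pn\otimes Pn$ one has $\hk\cdot K\hk\propto1+\chi t^2$, with $t=n\cdot\hk$ and $\chi=d^2-2$. The test function $|n\cdot w|^p$ gives
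\[
\lambda_p\ge p(p-1)\,a_d,\qquad
a_d=\frac1{\langle(1-t^2)^2\rangle}\Bigl\langle(1-t^2)^2\frac{(1+\chi)t^2}{1+\chi t^2}\Bigr\rangle .
\]
As $d\to\infty$, $t\to0$ and $\chi t^2\to\infty$ in probability, so $a_d\to1$. Hence $\lambda_p\to p(p-1)$, the largest value that (\ref{q}) allows for any flow. In the opposite limit $\beta\to\infty$ one has $\lambda_p=p+3p(p-2)/(d+2)$, which tends to $p$. For large $d$, compressibility thus takes the family (\ref{fam}) from a nearly maximal anomaly to almost none.

\subsection{Oscillations and logarithms}

Let $d=3$, $n=e_3$ and
\begin{equation}\label{chi}
R=P+\alpha Q+\varkappa\bigl[\hk\otimes(n\times\hk)+(n\times\hk)\otimes\hk\bigr],\qquad0<\varkappa^2\le\alpha .
\end{equation}
This tensor is nonnegative and invariant under rotations about $n$. The last term correlates $\nabla\cdot v$ with the vorticity along $n$. It needs both compressibility and a distinguished axis, and it breaks the mirror symmetry of (\ref{fam}).

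Here $K=\frac13(2+\alpha)I$. Using $\langle\hk_a\hk_b\hk_i\hk_j\rangle=(\delta_{ab}\delta_{ij}+\delta_{ai}\delta_{bj}+\delta_{aj}\delta_{bi})/15$, we find on polynomials of degree $N$
\begin{equation}\label{Lchi}
L=\frac{(4+\alpha)|w|^2\Delta+2(\alpha-1)N(N-1)+4\varkappa(N-1)\,(w\times n)\cdot\nabla}{5(2+\alpha)} .
\end{equation}
The last term generates rotations about $n$ and commutes with the other two. On $|w|^NY_{lm}(w/|w|)$ the eigenvalue is $\lambda_{N,l}-im\omega_N$, where
\[
\lambda_{N,l}=\frac{(4+\alpha)[N(N+1)-l(l+1)]+2(\alpha-1)N(N-1)}{5(2+\alpha)},\qquad
\omega_N=\frac{4\varkappa(N-1)}{5(2+\alpha)} .
\]
So all critical dimensions with $m\neq0$ are complex. For odd $N$ this includes the leading sector $l=1$.

\begin{theorem}\label{t4}
Take $f=0$, $\gamma>0$ and $G=e_1$. Put $r=\exp(-s/\eps)$ and let $\eps,\nu\to0$ at fixed $s>0$.

(a) For the ensemble (\ref{chi}), with $P_3$ the Legendre polynomial,
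\[
r^{-3}S_3(re_1)\to\tfrac35e^{\lambda_{3,1}s}\cos\omega_3s+\tfrac25e^{\lambda_{3,3}s}P_3(\cos\omega_3s).
\]
The number of sign changes of $S_3(re_1)$ in the inertial range tends to infinity.

(b) Add $\frac12(\hk_1^2-\hk_2^2)\,{\rm diag}(1,-1,0)$ to (\ref{chi}), and take $\alpha=1$, $\varkappa=\frac14$. Then, with $\mu=2/15$,
\[
r^{-2}[S_2(re_1)-S_2(re_2)]\to(1+\mu s)\,e^{\mu s}.
\]
\end{theorem}

\begin{proof}
(a) Write $w_1^3=|w|^3[\frac35P_1+\frac25P_3](w_1/|w|)$ and apply (\ref{win}). The rotation generated by (\ref{Lchi}) turns $G$ through the angle $\omega_3s$ about $n$, which gives the formula. At $s=j\pi/|\omega_3|$ the limit has the sign $(-1)^j$, for each $j\ge1$.

(b) The new tensor satisfies $R\ge\frac14I$ and $K=I$. The added term contributes $\frac1{15}(w_1^2-w_2^2)(\partial_1^2-\partial_2^2)$ to (\ref{Lchi}). For $F_1=w_1^2-w_2^2$ and $F_2=2w_1w_2$ one gets
\[
LF_1=\mu(2F_1+F_2),\qquad LF_2=-\mu F_1 .
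\]
This is a Jordan block with eigenvalue $\mu$, and $e^{sL}F_1=e^{\mu s}[F_1+\mu s(F_1+F_2)]$. Now apply (\ref{win}).
\end{proof}

Since $s=\eps\ln(1/r)$, the leading term in (a) is a power of $r$ multiplied by a periodic function of $\ln r$. The expression in (b) is a power of $r$ with a logarithmic factor.

\section{Conclusion}\label{s6}

We have shown that the operator (\ref{L}) determines the exponents of the actual structure functions to first order in $\eps$, for all real orders $p\ge2$ and for arbitrary anisotropy and compressibility. Compressibility strengthens the anomaly when the anisotropy is weak. When the anisotropy is strong it can weaken the anomaly at all even orders $N\ge4$, so the conclusion of Ref.~\cite{JJRS} does not hold in general. The oscillations and logarithms anticipated in Ref.~\cite{AAHN} occur in ensembles that lack the mirror symmetry of (\ref{fam}).

These results have limits. The threshold $\eps_0$ depends on $p$ and on the ensemble. The exponents $\zeta_p^+$ and $\zeta_p^-$ are shown to agree only up to $O(\eps^{3/2})$. The oscillations and logarithms are established on ranges $\ln(1/r)\le s/\eps$ with $s$ arbitrary but fixed, and not for $r\to0$ at fixed $\eps$. Nothing is claimed about the Kolmogorov value $\eps=2/3$.

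\section*{Appendix: existence of steady states}

Fix $\eps$ and $\nu$. Cut the velocity spectrum off at $|k|\le\Lambda$, building all the fields $W^\Lambda$ from one white noise. For a smooth velocity, the theory of stochastic flows \cite{Kun} gives the solution
\[
\vartheta^\Lambda(t,x)=\E_{\rm mol}\int_{-\infty}^te^{-\gamma(t-s)}\bigl[B(ds,X_s)-G\cdot W^\Lambda(ds,X_s)\bigr],
\]
provided the backward It\^o integral converges. Here $X$ is the backward trajectory from $(t,x)$, and $\E_{\rm mol}$ averages over its molecular noise. We first bound the moments uniformly in $\Lambda$.

If $\gamma>0$, the integral before averaging has the deterministic quadratic variation $[C_f(0)+G\cdot D^\Lambda(0)G]/(2\gamma)$. It is therefore Gaussian, and Jensen's inequality gives the bound.

Now let $\gamma=0$, $G=0$ and $d\ge3$. Given the velocity, $\vartheta^\Lambda$ is Gaussian with variance at most $\E_{\rm mol}\int_0^\infty|C_f(y_s)|\,ds$, where $y_s$ is the separation of two trajectories. By Khasminskii's lemma it suffices to bound $\E_y\int_0^\infty|C_f(y_s)|\,ds$ uniformly in the starting point $y$.

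The generator of $y_s$ is $M(y):\nabla^2$, with $M=2\nu I+D^\Lambda(0)-D^\Lambda(y)$. It is uniformly elliptic. After a linear change of variables, $M$ is close to $I$ for large $\rho=|y|$ and large $\Lambda$. So there is a positive continuous function $h_0(\rho)\le({\rm tr}\,M-M_{\rho\rho})/M_{\rho\rho}$ that is constant near zero and equals $3/2$ for large $\rho$.

The solution of $V''+h_0V'/\rho=-(1+\rho)^{-3}$ with $V'(0)=0$ satisfies $V'\le0$ and $V'=O(\rho^{-3/2})$. Thus $V$ is bounded, and $M:\nabla^2V\le-c_0(1+\rho)^{-3}$ for some $c_0>0$. It\^o's formula gives the required bound.

Finally, take a weak $L^2$ limit of $\vartheta^\Lambda(0,0)$ along a subsequence, and translate it with the space-time shifts of the noises. These shifts act strongly continuously on every $L^p$, so the resulting field is adapted, stationary and $L^p$-continuous, and it has all moments. The integrands in (\ref{ito}) are linear in $\vartheta^\Lambda$. They are bounded in $L^2$ by the estimates in the proof of Lemma~\ref{l1}, and they converge weakly. The It\^o integral is a bounded linear map, so the limit satisfies (\ref{ito}).

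\end{document}
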